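\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\bar p}
\newcommand{\bPhi}{\overline{\Phi}}
\newcommand{\norm}[1]{\|#1\|}

\title{Detection Thresholds for Sparse Anisotropic \\ and Spherical Random Geometric Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

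\begin{document}
\maketitle

\begin{abstract}
We determine when a random geometric graph with anisotropic Gaussian latent vectors can be distinguished from an Erd\H{o}s--R\'enyi graph, allowing the edge probability $p$ to vanish.
Let $\alpha$ be the spectrum of the covariance and $L=\log(1/p)$.
For $n^{-3/2+\delta}\le p\le 1/2$, the total variation distance between the two graphs tends to zero if and only if
\[
(npL)^3\ll(\norm{\alpha}_2/\norm{\alpha}_3)^6
\qquad\text{and}\qquad
n^{3/2}pL^2\ll(\norm{\alpha}_2/\norm{\alpha}_4)^4 .
\]
The exponent $3/2$ in the range of $p$ is optimal.
The case of fixed $p$, where the second condition is redundant, is due to Brennan, Bresler, and Huang.
Our proof also shows that the spherical model is indistinguishable from Erd\H{o}s--R\'enyi whenever $d\gg(npL)^3$ and $p\gtrsim 1/n$.
This settles the conjecture of Bubeck, Ding, Eldan, and R\'acz in its entire range, including constant average degree.
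\end{abstract}

\section{Introduction}

Many networks are modeled by giving each vertex a hidden vector of features and joining vertices whose features are aligned.
When there are many features, the resulting graph may carry no trace of them.
Bubeck, Ding, Eldan, and R\'acz \cite{BDER16} made this a hypothesis testing problem: given one graph on $n$ vertices, decide whether it is a random geometric graph (RGG) or an Erd\H{o}s--R\'enyi graph $G(n,p)$ of the same density.
Eldan and Mikulincer \cite{EM20} posed the problem for features of unequal importance.

\begin{definition}[Anisotropic RGG]
Let $p\in(0,1)$ and $\alpha\in\bbR_{>0}^d$, and draw $X_1,\dots,X_n$ independently from $\cN(0,\mathrm{diag}(\alpha))$.
The graph $G(n,p,\alpha)$ joins $u\neq v$ when $\langle X_u,X_v\rangle$ is at least the threshold that makes this event have probability $p$.
\end{definition}

For dense graphs the answer is known. Below, $\TV$ is total variation distance.

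\begin{theorem}[\cite{EM20,BBH24}]\label{thm:dense}
Fix $p\in(0,1)$.
\begin{enumerate}[label=(\alph*)]
\item If $n^3\ll(\norm{\alpha}_2/\norm{\alpha}_3)^6$, then $\TV(G(n,p),G(n,p,\alpha))\to0$.
\item If $n^3\gg(\norm{\alpha}_2/\norm{\alpha}_3)^6$, then $\TV(G(n,p),G(n,p,\alpha))\to1$.
\end{enumerate}
\end{theorem}

Part (b) is from \cite{EM20}. Part (a) is the main theorem of Brennan, Bresler, and Huang \cite{BBH24}, who show that the whole matrix of inner products is close to a Gaussian matrix.
Such an argument cannot exploit the fact that a sparse graph reveals much less than this matrix does.

Our main result gives the threshold for dense and sparse graphs alike.
Put $\bp=\min(p,1-p)$, $L=\log(1/\bp)$, and
\[
A=(n\bp L)^{3/2}\,\frac{\norm{\alpha}_3^3}{\norm{\alpha}_2^3},
\qquad
B=n^{3/2}\bp L^2\,\frac{\norm{\alpha}_4^4}{\norm{\alpha}_2^4}.
\]

\begin{theorem}[Main result]\label{thm:main}
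Fix $\delta\in(0,1/2]$. Let $p,d,\alpha$ depend arbitrarily on $n$, subject to $\bp\ge n^{-3/2+\delta}$.
\begin{enumerate}[label=(\alph*)]
\item $\TV(G(n,p),G(n,p,\alpha))\le C_\delta(A+B)$, where $C_\delta$ depends only on $\delta$.
\item If $A+B\to\infty$, then $\TV(G(n,p),G(n,p,\alpha))\to1$. If $A+B$ is bounded away from zero, then so is this distance for large $n$.
\end{enumerate}
In particular, the distance tends to zero if and only if $A+B\to0$.
\end{theorem}

The quantities $A$ and $B$ are the signal-to-noise ratios, near the threshold, of the signed triangle and signed wedge counts
\[
\Theta_\triangle=\sum_{u<v<w}(G_{uv}-p)(G_{vw}-p)(G_{wu}-p),
\qquad
\Theta_\wedge=\sum_u\ \sum_{v<w,\ v,w\ne u}(G_{uv}-p)(G_{uw}-p).
\]
Since $\norm{\alpha}_4\le\norm{\alpha}_3$, we have $B\le A^{4/3}/(\sqrt n\,\bp)$.
So for $\bp\gtrsim n^{-1/2}$ the threshold is $(n\bp L)^3\asymp(\norm{\alpha}_2/\norm{\alpha}_3)^6$, which contains Theorem~\ref{thm:dense}(a).
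For sparser graphs no single effective dimension suffices: the $\ell^4$ norm, which \cite{BBH24} removed from the dense problem, is needed again.
If one eigenvalue dominates both $\norm{\alpha}_3$ and $\norm{\alpha}_4$, wedges set the threshold as soon as $\bp\ll n^{-1/2}$.
If $\alpha=1^d$, the threshold is $d\asymp\max\{(n\bp L)^3,\,n^{3/2}\bp L^2\}$.

\begin{remark}
The exponent $3/2$ cannot be increased.
Take $d=1$, $\alpha=1$, and $p=n^{-\gamma}$ with $3/2<\gamma<2$, so that $A+B\to0$.
The connection threshold is at most $L$, because $\PP(X_1X_2\ge L)\le\PP(X_1^2+X_2^2\ge2L)=p$.
Hence the $n^{1-\gamma/2-o(1)}$ vertices with $X_u\ge\sqrt L$ form a clique, while $G(n,p)$ has no triangle with high probability.
We do not treat $\bp=n^{-3/2+o(1)}$, and we do not compute the limiting distance when $A+B\asymp1$.
\end{remark}

\subsection{The Spherical Model}

For $d\ge2$, define $G(n,p,d)$ in the same way with $X_u$ uniform on $\mathbb S^{d-1}$.
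Signed triangles detect this graph when $d\ll(npL)^3$ \cite{BDER16,LMSY22}.
It is conjectured that no test succeeds when $d\gg(npL)^3$, for all $1/n\lesssim p\le1/2$.
This was stated for $p=c/n$ in \cite{BDER16}, and in general in \cite{LMSY22}.
The widest range in which it has been proved is $p\ge n^{-1+\delta}$, by Du, Mao, Sun, Wu, and Xu \cite{DMS26b}.
For $p=c/n$ the best known sufficient condition is $d\gg\log^{36}n$ \cite{LMSY22}, against the conjectured $d\gg\log^3n$.
Our method proves the full conjecture.

\begin{theorem}\label{thm:sphere}
There is a universal constant $C$ such that for all $n\ge3$, $d\ge2$, and $p\in(0,1)$,
\[
\TV(G(n,p),G(n,p,d))\le C\sqrt{\frac{\big((1+n\bp)L\big)^3}{d}}.
\]
\end{theorem}

Thus at constant average degree, geometry is lost at $d\asymp\log^3n$ on the sphere, but only at $d\asymp\sqrt n\log^2n$ for isotropic Gaussian vectors.

\subsection{Techniques}

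As in \cite{BBH24}, we change one latent coordinate at a time and pay for each change with a $\chi^2$ bound.
We work with the graph rather than the matrix of inner products, and we change only signs.
Coordinate $k$ contributes to the pair $uv$ a term whose sign is a product $\zeta_u\zeta_v$ of vertex signs.
We replace this product by a sign drawn independently for each pair.
The replacement is invisible on forests, so its cost is a sum over cycles (Lemma~\ref{lem:cycles}).
This holds even if all magnitudes and most other coordinates are revealed.

The signs replaced earlier act as noise that hides the next replacement.
Suppose this noise has standard deviation $\sigma\lesssim L^{-1/2}$ and the coordinate has weight $a_k$.
Then the cost is of order $(np\sqrt L\,a_k^2/\sigma)^{3/2}$.
There is almost no noise at the start, but the singularity $(\sigma^2)^{-3/4}$ is integrable in the variance $\sigma^2$.
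Taking the coordinates in increasing order of weight, the costs therefore sum to $O(A)$.
No estimate on the posterior law of the latent vectors is needed.

Once all signs are replaced, the edges are conditionally independent with probabilities close to $p$.
A second moment computation then applies (Lemma~\ref{lem:soft}).
Its tree terms give $B$ for Gaussian vectors and are negligible on the sphere.

\subsection{Related Work}

High-dimensional RGGs were first studied in \cite{DGLU11}.
For the sparse spherical model, polynomially suboptimal bounds were obtained in \cite{BBN20,LMSY22}.
The conjectured threshold was proved for $p\ge n^{-1/5}\mathrm{polylog}(n)$ by Hunter, Milojevi\'c, and Sudakov \cite{HMS26}, and for $p\gtrsim n^{-2/3}/\log n$ in \cite{DMS26a}, before \cite{DMS26b} reached polynomial average degree.
The last two papers analyze the posterior of the latent points and bound the Kullback--Leibler divergence, whereas we bound only total variation.
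Other recent work treats general connection kernels \cite{MWX26,HL26}, the critical window at fixed $p$ \cite{MW26}, and estimation in the dense anisotropic model \cite{MM26}.

Bangachev and Bresler \cite{BB24} analyzed low-degree tests for isotropic models, and found that wedges can outperform triangles for sparse Gaussian RGGs.
Their localization of dependence to a few ``fragile'' edges is related in spirit to our sum over cycles.
Lemma~\ref{lem:cycles} is the classical high-temperature expansion of the Ising model.
Its edge weights are the contraction coefficients used in information percolation \cite{AB20,PW20}.

\subsection{Notation and Preliminaries}

The symbols $c,C$ and the constants implicit in $\lesssim$, $\asymp$, $O(\cdot)$ are universal and positive.
We write $\varphi$ and $\bPhi$ for the standard Gaussian density and upper tail, and use $\varphi(z)\asymp(1+z)\bPhi(z)$ for $z\ge0$.
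Let
\[
a=\alpha/\norm{\alpha}_2,\qquad a_*=\max_la_l,\qquad s_j=\sum_la_l^j .
\]
Then $s_2=1$ and $s_3^2\le s_4\le a_*s_3\le s_3^{4/3}$.
From $4\TV^2\le\chi^2$ and $\TV\le1$ we get
\begin{equation}\label{eq:chi}
1+\chi^2(P,Q)\le e^S\quad\Longrightarrow\quad\TV(P,Q)\le\sqrt S .
\end{equation}

We use two Gaussian tail bounds. Let $g$ be a standard Gaussian vector.
By hypercontractivity \cite{OD14}, a polynomial $f$ of degree two in $g$ has $\norm f_4\lesssim\norm f_2$ and $\PP(|f|\ge z\norm f_2)\le Ce^{-cz}$.
By \cite[Lemma 1]{LM00}, for $b_l\ge0$ and $m>0$,
\begin{equation}\label{eq:LM}
\PP\Big(\Big|\sum_lb_l(g_l^2-1)\Big|>2\norm b_2\sqrt m+2\norm b_\infty m\Big)\le2e^{-m}.
\end{equation}

We also use the moderate deviation theorem of Jing, Shao, and Wang \cite[Theorem 2.3]{JSW03}.
We state it for weighted sums of signs, where their self-normalization is deterministic. Negative $z$ follows by symmetry.

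\begin{lemma}[\cite{JSW03}]\label{lem:cramer}
Let $S=\sum_lw_l\xi_l$ with independent uniform signs $\xi_l$. Put $\nu^2=\sum_lw_l^2$ and $\beta=\sum_l|w_l|^3/\nu^3$.
If $(1+|z|)^3\beta\le1$, then
\[
|\PP(S\ge z\nu)-\bPhi(z)|\lesssim(1+|z|)^3\beta\,\bPhi(|z|).
\]
\end{lemma}

\section{Proof of Main Results}\label{sec:main}

We handle both models together. The latent vectors $x_1,\dots,x_n\in\bbR^d$ are i.i.d.
In the \emph{Gaussian case} they have law $\cN(0,I_d)$.
In the \emph{spherical case} they are uniform on $\sqrt d\,\mathbb S^{d-1}$, and $a_l=d^{-1/2}$ for all $l$.
The graph is
\[
G_{uv}=\ind\Big\{\varsigma\sum_la_lx_{ul}x_{vl}\ge t\Big\},
\]
where $\varsigma\in\{\pm1\}$ is fixed and $t$ gives edge probability $p$.
Complementing the graph replaces $(p,\varsigma,t)$ by $(1-p,-\varsigma,-t)$.
By allowing both values of $\varsigma$, we may therefore assume from now on that $p\le1/2$ and $t\ge0$. Put $T=1+t$.

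\begin{definition}[Decoupled graph]
Let $\eta_{e,l}$ be independent uniform signs, indexed by pairs $e=uv$ and coordinates $l$, and independent of the latent vectors. Set
\[
G^\sharp_{uv}=\ind\Big\{\sum_la_l\eta_{uv,l}\,x_{ul}x_{vl}\ge t\Big\}.
\]
\end{definition}

The next lemma is the core of the argument. It is proved in Section~\ref{sec:decouple}.

\begin{lemma}\label{lem:decouple}
In both cases, if $T^3s_3\le10^{-3}$, then $\TV(G,G^\sharp)\lesssim(nTe^{-t^2/2})^{3/2}s_3$.
\end{lemma}

\subsection{From the Decoupled Graph to Erd\H{o}s--R\'enyi}

Given the latent vectors, the edges of $G^\sharp$ are independent with probabilities $\pi(x_u,x_v)$, where
\[
\pi(x,y)=\PP_\eta\Big(\sum_la_l\eta_lx_ly_l\ge t\Big).
\]
Let $p_x=\EE_y\pi(x,y)$ and $\mu=\EE(p_x-p)^2$.
The latent law is invariant under sign changes, so $p_x$ is also the conditional edge probability of a vertex with latent vector $x$ in $G$. In particular $\EE p_x=p$.
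In the spherical case $p_x=p$ and $\mu=0$. In the Gaussian case
\[
p_x=\bPhi(t/\sqrt{V_x}),\qquad V_x=\sum_la_l^2x_l^2,\qquad\EE V_x=1,\qquad\Var(V_x)=2s_4 .
\]

\begin{lemma}\label{lem:soft}
Let $\rho\in(0,1]$ and $b=\PP(|\pi(x,y)-p|>\rho p)$. Then
\[
\TV(G^\sharp,G(n,p))\lesssim(np\rho^2)^{3/2}+n^{3/2}\mu/p+n^2b/p .
\]
\end{lemma}
\begin{proof}
We may assume that $\lambda=np\rho^2$ is below a small constant.
Let $\tilde\pi$ be $\pi$ clipped to $[(1-\rho)p,(1+\rho)p]$.
As $\EE|\pi-\tilde\pi|\le b$, replacing $\pi$ by $\tilde\pi$ costs at most $n^2b$ in total variation.
Put $f=(\tilde\pi-p)/\sqrt{p(1-p)}$ and $f_1(x)=\EE_yf(x,y)$. Then
\[
n\norm f_\infty^2\le2\lambda,\qquad(\EE f)^2\lesssim b^2/p,\qquad\norm{f_1}_2^2\lesssim(\mu+b)/p .
\]
For a set $H$ of edges, let $f(H)=\EE\prod_{uv\in H}f(x_u,x_v)$.
These are the Fourier coefficients of the likelihood ratio of the clipped model with respect to $G(n,p)$.
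They factor over connected components, so
\[
1+\chi^2=\sum_Hf(H)^2\le\exp\Big(\sum_{H\ne\emptyset\text{ connected}}f(H)^2\Big).
\]

Single edges contribute $O(n^2b^2/p)$ to the exponent.
For a tree with $j\ge2$ edges, integrating out two leaves gives $|f(H)|\le\norm{f_1}_2^2\norm f_\infty^{j-2}$.
There are at most $(Cn)^{j+1}$ such trees, so together they contribute $O(n^3\norm{f_1}_2^4)$.
Any other connected $H$ has $j\ge3$ edges and $v\le j$ vertices. The number of these is at most
\[
\sum_{v\le\min(j,n)}\binom nv\binom{\binom v2}{j}\le\sum_{v\le\min(j,n)}C^jn^vv^{j-v}\le(C'n)^j .
\]
Using $|f(H)|\le\norm f_\infty^j$, they contribute $O(\lambda^3)$. Now apply \eqref{eq:chi}.
\end{proof}

\begin{lemma}\label{lem:kernel}
There is a universal $c_1>0$ with the following property.
Let $m\ge1$, $r=s_3^{1/3}$, and $D=r+ma_*$. Suppose that
\begin{equation}\label{eq:hyp}
LD^2\le c_1\qquad\text{and}\qquad e^{-m}\le LD^2p .
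\end{equation}
Then $\bPhi(t)\asymp p$, $T^2\asymp L$, and
\[
\PP\big(|\pi(x,y)-p|>CLD^2p\big)\lesssim e^{-m},\qquad\mu\lesssim p^2L^2s_4+e^{-m}.
\]
\end{lemma}
\begin{proof}
Let $w_l=a_lx_ly_l$. We first show that, with probability $1-O(e^{-m})$,
\begin{equation}\label{eq:good}
\sum_l|w_l|^3\lesssim D^3,\qquad\Big|\sum_lw_l^2-1\Big|\lesssim D^2 .
\end{equation}
Start with the Gaussian case. The function $(\sum_la_l^3x_l^6)^{1/6}$ is $\sqrt{a_*}$-Lipschitz and has mean $O(\sqrt r)$.
By Gaussian concentration, $\sum_la_l^3x_l^6\lesssim D^3$ with probability $1-e^{-m}$, and likewise for $y$.
Cauchy--Schwarz then gives the first bound.
On the same event, $b_l=a_l^2x_l^2$ satisfies
\[
\norm b_\infty\lesssim a_*D,\qquad
\norm b_2^2\le\Big(\sum_la_l^3x_l^6\Big)^{2/3}s_6^{1/3}\lesssim a_*D^3 ,
\]
where we used $s_6\le a_*^3r^3$. The weights $b_l=a_l^2$ obey the same two bounds.
Since $ma_*\le D$, inequality \eqref{eq:LM} shows that $\sum_lw_l^2-V_x$, $V_x-1$, and $V_y-1$ are all $O(D^2)$ with probability $1-O(e^{-m})$.
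This proves \eqref{eq:good}.
Spherical vectors are obtained from Gaussian ones by dividing by $\sqrt{V_x}$ and $\sqrt{V_y}$, so \eqref{eq:good} holds for them too.

On the event \eqref{eq:good}, Lemma~\ref{lem:cramer} gives
\[
\PP_\eta\Big(\sum_l\eta_lw_l\ge z\Big)=(1+O(LD^2))\,\bPhi(z)\qquad\text{for }0\le z\le2\sqrt L .
\]
We have $\bPhi(2\sqrt L)\le p^2/2\le p/4$.
Averaging over $x,y$ and using \eqref{eq:hyp}, the threshold $2\sqrt L$ would give edge probability less than $p$. Hence $t\le2\sqrt L$.
Averaging with $z=t$ now gives $\bPhi(t)=(1+O(LD^2))p$.
This implies $T^2\asymp L$ and the claim about $\pi$.

It remains to bound $\mu$ in the Gaussian case.
When $|V_x-1|\lesssim D^2$, we have $|p_x-\bPhi(t)|\lesssim pL|V_x-1|$.
Therefore $\mu\le\EE(p_x-\bPhi(t))^2\lesssim p^2L^2s_4+e^{-m}$.
\end{proof}

Under \eqref{eq:hyp} we have $e^{-t^2/2}\asymp pT$ and $T^3s_3\lesssim(LD^2)^{3/2}$.
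If $c_1$ is small enough, Lemmas~\ref{lem:decouple}, \ref{lem:soft}, and~\ref{lem:kernel} thus combine to give
\begin{equation}\label{eq:master}
\TV(G,G(n,p))\lesssim(npL)^{3/2}s_3+(npL^2D^4)^{3/2}+n^{3/2}\mu/p+n^2e^{-m}/p .
\end{equation}

\subsection{Detection Lower Bound for Anisotropic RGGs}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume that $B$ is below a small constant depending on $\delta$.
We have $r^6\le s_4\le3Bn^{-\delta}$.
So $r$ is small in terms of $\delta$, $n\le r^{-6/\delta}$, and $L\le(9/\delta)\log(1/r)$.
Take $m=r^{-1/3}$. Since $a_*\le r$, we have $r\le D\le2r^{2/3}$. For small enough $r$ it follows that
\[
LD^2\le c_1,\qquad LD^4\le r^2,\qquad e^{-m}\le n^{-10}r^3 .
\]
In particular \eqref{eq:hyp} holds.
The first term of \eqref{eq:master} is $A$, and the second is at most $(npLr^2)^{3/2}=A$.
The last is at most $n^{-6}r^3\lesssim A$.
By Lemma~\ref{lem:kernel}, the third is $O(B+n^{3/2}e^{-m}/p)=O(A+B)$.
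\end{proof}

\subsection{Detection Lower Bound for Spherical RGGs}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Take $m=d^{1/3}$. We may assume that $m\ge C_1(1+np)L$ for a large constant $C_1$.
Considering $p\le n^{-1/2}$ and $p>n^{-1/2}$ separately shows $(1+np)L\gtrsim L+\log n$. Hence $n^2/p\le e^{m/2}$.
Here $r=d^{-1/6}$ and $D=2r$, so $LD^2=4L/m$ and \eqref{eq:hyp} holds.
Since $LD^4\lesssim r^2$, the first two terms of \eqref{eq:master} are $O((npL)^{3/2}d^{-1/2})$.
The third vanishes, and the last is at most $e^{-m/2}\lesssim d^{-1/2}$.
\end{proof}

\section{Proof of TV Bound for the Decoupled Graph}\label{sec:decouple}

This section proves Lemma~\ref{lem:decouple}. We assume $T^3s_3\le10^{-3}$ throughout, so that $a_*\le1/(10T)$.
The first lemma bounds the cost of replacing the signs in one coordinate.

\begin{lemma}\label{lem:cycles}
For each pair $e$, let $q_e\in[0,1]$ and $|\Delta_e|\le\min(q_e,1-q_e)$.
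Under $Q$, the edges are independent with probabilities $q_e$.
Under $P$, we draw independent uniform signs $\zeta_u$, and then include each $e=uv$ independently with probability $q_e+\Delta_e\zeta_u\zeta_v$.
Let $\kappa_e=\Delta_e^2/(q_e(1-q_e))$, with $0/0=0$. Then
\[
\TV(P,Q)^2\le\sum_{\cC}\prod_{e\in\cC}\kappa_e,
\]
where $\cC$ ranges over the cycles of the complete graph.
\end{lemma}
\begin{proof}
Let $\zeta'$ be an independent copy of $\zeta$. Computing the second moment of the likelihood ratio edge by edge,
\[
1+\chi^2(P,Q)=\EE\prod_{e=uv}(1+\kappa_e\zeta_u\zeta_v\zeta'_u\zeta'_v)=\sum_H\prod_{e\in H}\kappa_e ,
\]
where $H$ ranges over edge sets with all degrees even.
Each such $H$ is an edge-disjoint union of cycles, so the sum is at most $\prod_\cC(1+\prod_{e\in\cC}\kappa_e)$. Apply \eqref{eq:chi}.
\end{proof}

We will split the coordinates into a small set $I$, which supplies the noise, and the rest, which are revealed.
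The next lemma bounds the joint density of the revealed contributions along a cycle of any length.

\begin{lemma}\label{lem:density}
Let $I\subset[d]$ satisfy $\sum_{l\in I}a_l^2\le1/2$, and let $\cC$ be a cycle of length $\ell$.
Fix arbitrary signs $\eta_{e,l}$, and put $Y_e=\sum_{l\notin I}a_l\eta_{e,l}x_{ul}x_{vl}$ for $e=uv\in\cC$.
Let $x^I$ be the array of coordinates in $I$ of the vertices of $\cC$.
In both cases, every measurable $F\ge0$ satisfies
\[
\EE F(x^I,Y)\le C^\ell\,\EE\int_{\bbR^\ell}F(g^I,y)\prod_{e\in\cC}e^{t^2/2-ty_e}\,\de y ,
\]
where $g^I$ has independent standard Gaussian entries.
\end{lemma}
\begin{proof}
First let the latent vectors be Gaussian. For vertices $u$ of $\cC$, put $Z_u=\sum_{l\notin I}a_lx_{ul}^2$.
We claim that $Y$, and also the pair $(Y,Z)$, has a density bounded by $C^\ell\prod_ee^{t^2/2-ty_e}$.
For real $\theta_e,\theta_u$, consider
\[
\Psi(\theta)=\EE\exp\Big(\sum_e(t+\ii\theta_e)Y_e+\ii\sum_u\theta_uZ_u\Big).
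\]
Let $M_l$ be the adjacency matrix of $\cC$ with signs $\eta_{e,l}$.
Let $N_l$ be the symmetric matrix with entries $\eta_{e,l}\theta_e$ on the edges of $\cC$ and $2\theta_u$ on the diagonal.
Since $\norm{M_l}_{\rm op}\le2$, the matrix $R_l=\mathrm{Id}-ta_lM_l$ has spectrum in $[1/2,3/2]$.
Gaussian integration gives
\begin{equation}\label{eq:Psi}
|\Psi(\theta)|=\prod_{l\notin I}\det(R_l)^{-1/2}\det\big(\mathrm{Id}+a_l^2(R_l^{-1/2}N_lR_l^{-1/2})^2\big)^{-1/4}.
\end{equation}
We have $\tr M_l=0$, $\tr M_l^2=2\ell$, and $\tr|M_l|^3\le4\ell$.
Also $-\log(1-z)\le z+z^2/2+|z|^3$ for $|z|\le1/2$. Hence
\[
\prod_{l\notin I}\det(R_l)^{-1/2}\le\exp\big(\ell(t^2/2+2t^3s_3)\big)\le C^\ell e^{\ell t^2/2}.
\]

To bound the second determinant, orient $\cC$ and put $\rho_e^2=\theta_e^2+\theta_u^2$, where $u$ is the initial vertex of $e$.
Greedy coloring partitions the edges of $\cC$ into at most five induced matchings.
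The principal submatrix of $N_l$ on the vertices of one such matching is block diagonal, with a $2\times2$ block for each of its edges.
The singular values of $R_l^{-1/2}N_lR_l^{-1/2}$ dominate $2/3$ times those of $N_l$, which in turn dominate those of this submatrix.
So the second determinant in \eqref{eq:Psi} is at least the product of $1+a_l^2\rho_e^2/2$ over the matching.
Taking the geometric mean over the five matchings, it is at least $\prod_{e\in\cC}(1+a_l^2\rho_e^2/2)^{1/5}$.

As $a_l\le1/10$, concavity gives $\log(1+a_l^2z)\ge100a_l^2\log(1+z/100)$ for $z\ge0$.
Using $\sum_{l\notin I}a_l^2\ge1/2$, we obtain
\[
|\Psi(\theta)|\le C^\ell e^{\ell t^2/2}\prod_{e\in\cC}(1+\rho_e^2/200)^{-5/2}.
\]
Each factor is integrable over $(\theta_e,\theta_u)\in\bbR^2$, and also over $\theta_e$ when $\theta_u=0$.
Fourier inversion for the laws tilted by $e^{t\sum_eY_e}$ proves the claim.
Since $x^I$ is independent of $(Y,Z)$, this settles the Gaussian case.

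For the spherical case, condition the Gaussian vectors on the event that $\norm{x_u}_2^2/\sqrt d\in[\sqrt d,\sqrt d+h]$ for every vertex $u$ of $\cC$.
By Stirling's formula for the $\chi^2_d$ density at $d$, this event has probability at least $(ch)^\ell$ for small $h$.
Given $x^I$, it confines each $Z_u$ to an interval of length $h$.
The density bound for $(Y,Z)$ therefore gives the stated inequality for the conditioned law, with a constant independent of $h$.
As $h\to0$ the conditioned law converges weakly to the spherical one, and domination by a fixed locally finite measure passes to weak limits.
\end{proof}

We next estimate the weight of a single edge. Fix $k\in I$.
For $w\in\bbR_{\ge0}^I$, let $S=\sum_{l\in I}w_l\xi_l$ with independent uniform signs $\xi_l$. For $y\in\bbR$, define
\[
q=\PP(S\ge y),\qquad\Delta=\EE[\xi_k\ind\{S\ge y\}],\qquad
\kappa(w,y)=\frac{\Delta^2}{q(1-q)},\qquad
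\Lambda(w)=\int_\bbR\kappa(w,y)e^{ty}\,\de y .
\]

\begin{lemma}\label{lem:edge}
Suppose that $a_k=\max_{l\in I}a_l$, and that $\tau^2=\sum_{l\in I}a_l^2$ satisfies $t\tau\le1$.
Let $w_l=a_l|g_lg_l'|$ for independent standard Gaussians $g_l,g'_l$. Then $\norm{\Lambda(w)}_3\lesssim a_k^2/\tau$.
\end{lemma}
\begin{proof}
Fix $w$, and let $\nu,\beta$ be as in Lemma~\ref{lem:cramer}. Put $\omega=\beta+w_k/\nu$ and $z=|y|/\nu$. We claim that
\begin{equation}\label{eq:kappa}
\kappa(w,y)\lesssim\min(\omega,1)^2(1+z)^6\,\PP(S\ge|y|).
\end{equation}
Since $|\Delta|\le\min(q,1-q)$, we always have $\kappa\le2\min(q,1-q)\le2\PP(S\ge|y|)$.
So we may assume that $(1+z)^3\omega$ is below a small constant.
Then Lemma~\ref{lem:cramer} gives $\min(q,1-q)\asymp\bPhi(z)\asymp\PP(S\ge|y|)$. Applied at $y\pm2w_k$, it also gives
\[
2\Delta=\PP(y-w_k\le S-w_k\xi_k<y+w_k)\le\PP(y-2w_k\le S<y+2w_k)\lesssim(1+z)^3\omega\,\bPhi(z).
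\]
This proves \eqref{eq:kappa}.

The probability $\PP(S\ge|y|)$ is at most $e^{-z^2/2}$, and also at most $e^{-2t|y|}\prod_l\cosh(2tw_l)$.
Inserting the geometric mean of these bounds in \eqref{eq:kappa} and integrating,
\[
\Lambda(w)\lesssim\min(\omega,1)^2\,\nu\,U,\qquad U=\prod_{l\in I}\cosh(2tw_l)^{1/2}.
\]

Now let $w$ be random. As $ta_l\le1/10$ and $t\tau\le1$,
\[
\EE U^6\le\prod_{l\in I}\EE\cosh(6tw_l)=\prod_{l\in I}(1-36t^2a_l^2)^{-1/2}\lesssim1 .
\]
By H\"older's inequality, it remains to show that $\norm{\min(\omega,1)^2\nu}_6\lesssim a_k^2/\tau$.
On the event $\nu^2\ge\tau^2/2$,
\[
\omega^2\nu\lesssim\tau^{-5}\Big(\sum_lw_l^3\Big)^2+\tau^{-1}w_k^2 .
\]
The right side has $L^6$ norm $O(a_k^2/\tau)$, because $\norm{\sum_lw_l^3}_{12}\lesssim\sum_{l\in I}a_l^3\le a_k\tau^2$.
The lower tail bound for sums of independent nonnegative variables gives
\[
\PP(\nu^2<\tau^2/2)\le\exp\Big(-\frac{\tau^4}{8\sum_l\EE w_l^4}\Big)\le\exp\Big(-\frac{\tau^2}{72a_k^2}\Big).
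\]
So this event contributes at most $\tau e^{-c\tau^2/a_k^2}\lesssim a_k^2/\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decouple}]
Order the coordinates so that $a_1\le\dots\le a_d$, and put $\sigma_k^2=\sum_{l\le k}a_l^2$.
Define $G^{(k)}$ like $G^\sharp$, but with $\eta_{e,l}=\varsigma$ for $l>k$.
Thus $G^{(0)}=G$ and $G^{(d)}=G^\sharp$.
To compare $G^{(k-1)}$ with $G^{(k)}$, let
\[
I=\{k\}\cup\{l<k:\sigma_l\le1/(2T)\},\qquad\tau^2=\sum_{l\in I}a_l^2 .
\]
Then $\tau^2\le1/(4T^2)+a_*^2\le1/(2T^2)$.
If some $l<k$ is missing from $I$, the first such $l$ has $a_l\le a_k$, so $\tau\ge\sigma_l>1/(2T)$. Otherwise $\tau=\sigma_k$. In either event
\begin{equation}\label{eq:tau}
\tau\ge\min\{\sigma_k,1/(2T)\}.
\end{equation}

Condition on all $|x_{ul}|$ with $l\in I$, and on all $x_{ul}$ and $\eta_{e,l}$ with $l\notin I$.
This fixes the weights $w_{e,l}=a_l|x_{ul}x_{vl}|$ for $l\in I$.
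It also fixes the sums $Y_e=\sum_{l\notin I}a_l\eta_{e,l}x_{ul}x_{vl}$, which are the same in both graphs.
The signs of the $x_{ul}$ with $l\in I$ remain independent and uniform, in the spherical case as well.

In $G^{(k)}$, the terms with $l\in I$ are $w_{e,l}\xi_{e,l}$, where the $\xi_{e,l}$ are independent uniform signs.
In $G^{(k-1)}$ the same is true, except that $\xi_{uv,k}$ is replaced by $\varsigma\zeta_u\zeta_v$, where $\zeta_u$ is the sign of $x_{uk}$.
The two conditional laws are therefore the laws $Q$ and $P$ of Lemma~\ref{lem:cycles}, with $\kappa_e=\kappa(w_e,t-Y_e)$.
By convexity of total variation and Jensen's inequality,
\[
\TV(G^{(k-1)},G^{(k)})^2\le\sum_\cC\EE\prod_{e\in\cC}\kappa(w_e,t-Y_e).
\]

For a cycle of length $\ell$, apply Lemma~\ref{lem:density} conditionally on the signs $\eta$, and substitute $t-y_e$ for $y_e$. This gives
\[
\EE\prod_{e\in\cC}\kappa(w_e,t-Y_e)\le(Ce^{-t^2/2})^\ell\,\EE\prod_{e\in\cC}\Lambda(w_e),
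\]
where the weights on the right are formed from Gaussian coordinates.
Split $\cC$ into three matchings. Within each, the variables $\Lambda(w_e)$ are independent.
By H\"older's inequality and Lemma~\ref{lem:edge}, the last expectation is at most $\norm\Lambda_3^\ell\le(Ca_k^2/\tau)^\ell$.

There are at most $n^\ell$ cycles of length $\ell$.
So the squared distance is at most $\sum_{\ell\ge3}\lambda_k^\ell$, where $\lambda_k=Cne^{-t^2/2}a_k^2/\tau$.
Since the distance is also at most one, it is $O(\lambda_k^{3/2})$. Summing over $k$ and using \eqref{eq:tau},
\[
\TV(G,G^\sharp)\lesssim(ne^{-t^2/2})^{3/2}\sum_ka_k^3\big(T^{3/2}+\sigma_k^{-3/2}\big).
\]
Finally, let $a(z)=a_k$ for $z\in(\sigma_{k-1}^2,\sigma_k^2]$, with $\sigma_0=0$.
This function is nondecreasing on $(0,1]$ and has integral $s_3$. Chebyshev's integral inequality gives
\[
\sum_ka_k^3\sigma_k^{-3/2}\le\int_0^1a(z)z^{-3/4}\,\de z\le s_3\int_0^1z^{-3/4}\,\de z=4s_3 .\qedhere
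\]
\end{proof}

\section{Detection Upper Bound for Anisotropic RGGs}

We now prove Theorem~\ref{thm:main}(b), in the Gaussian setting of Section~\ref{sec:main}. Put
\[
\eps=\sqrt{s_4},\qquad K(x,y)=\ind\Big\{\varsigma\sum_la_lx_ly_l\ge t\Big\}-p,\qquad\psi(x)=\EE_yK(x,y)=p_x-p .
\]
Suppose that a statistic has means differing by $M$ under $P$ and $Q$, and variance at most $v$ under each.
Centering it at the midpoint of the means and applying Cauchy--Schwarz gives $M^2\le(2v+M^2/2)\cdot2\TV(P,Q)$. That is,
\begin{equation}\label{eq:snr}
\TV(P,Q)\ge M^2/(M^2+4v).
\end{equation}
Under $G(n,p)$, the statistics $\Theta_\triangle$ and $\Theta_\wedge$ have mean zero and variances at most $n^3p^3$ and $n^3p^2$.
The following lemma provides the signal for wedges.

\begin{lemma}\label{lem:spread}
If $p$ is below a small constant, then $\EE(p-p_x)_+\gtrsim p\min(1,L\eps)$.
\end{lemma}
\begin{proof}
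The Paley--Zygmund inequality gives $\PP(V_x\ge1/2)\gtrsim1$. So $p\gtrsim\bPhi(\sqrt2t)$, and hence $t^2\gtrsim L$.
For independent $x,y$, the quadratic $V_x-V_y$ is symmetric with variance $4\eps^2$.
By Paley--Zygmund and Markov's inequality, the event $\{V_y+\eps\le V_x\le C\}$ has probability at least $c$.
The derivative of $\log\bPhi(t/\sqrt V)$ in $V$ is at least $t^2/(2V^2)$.
On this event we thus have $p_x\ge e^{cL\eps}p_y$, which forces $|\psi(x)|+|\psi(y)|\gtrsim p\min(1,L\eps)$.
To finish, note that $\EE(p-p_x)_+=\EE|\psi|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By passing to subsequences, it suffices to treat the three cases below.

\medskip\noindent\emph{Case 1: $L^{100}\eps\to0$.}
Let $\theta=\eps^{19/20}$ and $\Gamma(x,y)=\sum_la_l^2x_ly_l$.
Call $x$ \emph{good} if $|V_x-1|\le\theta$. Call a pair good if both vectors are good and $|\Gamma(x,y)|\le\theta$.
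A pair fails to be good with probability $O(\exp(-c\eps^{-1/20}))$.
This is smaller than every fixed power of $p\eps$, so it is absorbed in each error term below.

We have $\eps^{3/2}\le s_3\le\eps$ and $a_*\le\eps^{1/2}$, so Lemma~\ref{lem:kernel} applies with $m=\eps^{-1/20}$.
It gives $\varphi(t)\asymp p\sqrt L$, $t^2\lesssim L$, and $\mu\lesssim p^2L^2\eps^2$.
For good $x$ we have $|p_x-\bPhi(t)|\lesssim pL\theta$. Averaging gives the same bound for $|p-\bPhi(t)|$, and hence $|\psi(x)|\lesssim pL\theta$.

Define
\[
h(x,y)=\EE_zK(x,z)K(y,z),\qquad g(x)=\EE_yK(x,y)h(x,y).
\]
Given $x,y$, the two inner products with $z$ are jointly Gaussian, with variances $V_x,V_y$ and covariance $\Gamma$.
The derivative of a Gaussian orthant probability in the covariance is the joint density at the corner $(t,t)$.
For good pairs this density is $(1+O(L\theta))\varphi(t)^2$ at all covariances between $0$ and $\Gamma$. So good pairs satisfy
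\begin{equation}\label{eq:h}
h(x,y)=\varphi(t)^2\Gamma(x,y)+O(p^2L^2\theta^2),\qquad
|h(x,y)|\lesssim p^2L\theta,\qquad
\EE_z|K(x,z)K(y,z)|\lesssim p^2 .
\end{equation}
Gaussian regression gives
\[
\EE_yK(x,y)\Gamma(x,y)=\varsigma V_x^{-1/2}\varphi(t/\sqrt{V_x})\sum_la_l^3x_l^2 .
\]
For good $x$ we have $V_x^{-1/2}\varphi(t/\sqrt{V_x})=(1+o(1))\varphi(t)$ and $\EE_y|K(x,y)|\lesssim p$. Since $L^2\theta^2=o(s_3)$, it follows that
\[
\Big\|g-\varsigma\varphi(t)^3\sum_la_l^3x_l^2\Big\|_2=o(\varphi(t)^3s_3),
\qquad\text{so}\qquad|\EE g|\asymp\norm g_2\asymp p^3L^{3/2}s_3 .
\]

\emph{Triangles.} We have $|\EE\Theta_\triangle|\asymp n^3|\EE g|\asymp(np)^{3/2}A$.
Sort pairs of triangles by whether they share three, two, or one vertices. By \eqref{eq:h},
\[
\Var(\Theta_\triangle)\lesssim n^3p^3+n^4\EE[K^2h^2]+n^5\norm g_2^2
\lesssim n^3p^3\big(1+np^2L^2\theta^2+A^2/n\big).
\]
Also $np^2L^2\theta^2\lesssim npL\eps\le A^{2/3}$. The ratio $M^2/v$ in \eqref{eq:snr} is thus at least of order $A^2/(1+A^{2/3}+A^2/n)$.
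This proves both assertions along subsequences where $A\ge B$.

\emph{Wedges.} Suppose instead that $B>A$. Then $p<L(s_4/s_3)^2\le La_*^2\le L\eps$.
So $p\to0$, and $p^3\le pL^2\eps^2=Bn^{-3/2}$.
Lemma~\ref{lem:spread} now gives $\mu\asymp p^2L^2\eps^2$, and hence $\EE\Theta_\wedge\asymp n^3\mu\asymp n^{3/2}pB$.
We bound the expected product of two overlapping signed wedges according to the number of shared vertices.
\begin{itemize}
\item With three shared vertices, it is $O(p^2)$.
\item With two shared vertices, it is one of $\EE[K(x,y)^2\psi(x)^2]$, $\EE[K(x,y)^2\psi(x)\psi(y)]$, $\EE[g\psi]$, and $\EE h^2$. Each is $O(p\mu+p^4)$.
\item With one shared vertex, Cauchy--Schwarz bounds it by the larger of $\EE\psi^4$ and $\EE[\psi(x)h(x,y)\psi(y)]$. Both are $O(p^2\mu)$.
\end{itemize}
Therefore
\[
\frac{\Var(\Theta_\wedge)}{n^3p^2}\lesssim1+\frac{n\mu}p+np^2+n^2\mu
\lesssim1+\frac B{\sqrt n}+np^2+\sqrt n\,pB\lesssim1+B^{4/3}.
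\]
So $M^2/v\gtrsim B^2/(1+B^{4/3})$, and \eqref{eq:snr} again gives both assertions.

\medskip\noindent\emph{Case 2: $p\to0$ and $L^{100}\eps$ is bounded away from zero.}
We show that the distance tends to one. Constants in this case may depend on the lower bound for $L^{100}\eps$.
Let $N=n^{\delta/2}(1+np)$. Call $x$ \emph{heavy} if $np_x>N$, and let $\varpi$ be the probability of this event.
By Chernoff and union bounds, with high probability every heavy vertex of $G$ has degree at least $N/2$, while no vertex of $G(n,p)$ does.
If $\varpi\ge(\log n)/n$, a heavy vertex exists with high probability and we are done.
Otherwise, it suffices to distinguish $G(n,p)$ from $G$ conditioned on having no heavy vertex.

Under this conditioning the latent vectors are still i.i.d. Write $\tilde\EE$, $\tilde p_x$, $\tilde\mu$ for the resulting analogues of $\EE$, $p_x$, $\mu$.
Then $\tilde p_x\le p_x/(1-\varpi)\le2N/n$ for $x$ not heavy.
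Heavy vectors do not contribute to $\EE(p-p_x)_+$, so Lemma~\ref{lem:spread} gives
\[
\sqrt{\tilde\mu}\ge\tilde\EE(p-\tilde p_x)_+\ge\EE(p-p_x)_+-2\varpi p\gtrsim pL^{-99}.
\]
The conditional mean of $\Theta_\wedge$ is $M\asymp n^3\tilde\mu$.

Consider two overlapping wedges that span $3+j$ vertices.
Attach the $j$ vertices outside the first wedge by a forest of edges of the second, and bound its other edges using $|K|\le1$.
Integrating out these vertices costs $O(N/n)$ each. What remains is at most $\tilde\EE(\tilde p_x+p)^2\lesssim\tilde\mu+p^2$.
So under both laws the variance of $\Theta_\wedge$ is at most $v=Cn^3(\tilde\mu+p^2)N^2$, and
\[
\frac v{M^2}\lesssim\frac{N^2L^{400}}{n^3p^2}\lesssim L^{400}(n^{-\delta}+n^{\delta-1})\to0 .
\]
Now apply \eqref{eq:snr}.

\medskip\noindent\emph{Case 3: $p$ and $\eps$ are bounded away from zero.}
Undo the complementation, and pass to a subsequence along which the edge probability tends to some $p_0\in(0,1)$.
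Choose $n'\le n$ tending to infinity so slowly that $(n')^2|p-p_0|\to0$.
On $n'$ vertices, replacing $p$ by $p_0$ changes either model by $o(1)$ in total variation.
Since $s_3\ge\eps^{3/2}$ is bounded below, Theorem~\ref{thm:dense}(b) applies to the subgraphs induced on these vertices.
The distance therefore tends to one.
\end{proof}

\begin{thebibliography}{DMSWX26b}
\small

\bibitem[AB20]{AB20}
E.~Abbe and E.~Boix-Adser\`a.
An information-percolation bound for spin synchronization on general graphs.
\emph{Ann. Appl. Probab.} 30, 2020.

\bibitem[BB24]{BB24}
K.~Bangachev and G.~Bresler.
On the Fourier coefficients of high-dimensional random geometric graphs.
\emph{STOC}, 2024.

\bibitem[BBH24]{BBH24}
M.~Brennan, G.~Bresler, and B.~Huang.
Threshold for detecting high dimensional geometry in anisotropic random geometric graphs.
\emph{Random Structures Algorithms}, 2024. arXiv:2206.14896.

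\bibitem[BBN20]{BBN20}
M.~Brennan, G.~Bresler, and D.~Nagaraj.
Phase transitions for detecting latent geometry in random graphs.
\emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[BDER16]{BDER16}
S.~Bubeck, J.~Ding, R.~Eldan, and M.~Z. R\'acz.
Testing for high-dimensional geometry in random graphs.
\emph{Random Structures Algorithms} 49, 2016.

\bibitem[DGLU11]{DGLU11}
L.~Devroye, A.~Gy\"orgy, G.~Lugosi, and F.~Udina.
High-dimensional random geometric graphs and their clique number.
\emph{Electron. J. Probab.} 16, 2011.

\bibitem[DMSWX26a]{DMS26a}
H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu.
Resolution of the detection threshold conjecture for random geometric graphs in the $d>n$ regime.
arXiv:2607.02013, 2026.

\bibitem[DMSWX26b]{DMS26b}
H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu.
Sharp detection thresholds for random geometric graphs with polynomial average degrees.
arXiv:2610.08517, 2026.

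\bibitem[EM20]{EM20}
R.~Eldan and D.~Mikulincer.
Information and dimensionality of anisotropic random geometric graphs.
In \emph{Geometric Aspects of Functional Analysis}, Springer, 2020.

\bibitem[HL26]{HL26}
D.~Huang and S.~Li.
Detecting random geometric graphs with general kernel.
arXiv:2610.12765, 2026.

\bibitem[HMS26]{HMS26}
Z.~Hunter, A.~Milojevi\'c, and B.~Sudakov.
Distinguishability threshold for random geometric graphs.
arXiv:2607.22480, 2026.

\bibitem[JSW03]{JSW03}
B.-Y. Jing, Q.-M. Shao, and Q.~Wang.
Self-normalized Cram\'er-type large deviations for independent random variables.
\emph{Ann. Probab.} 31, 2003.

\bibitem[LM00]{LM00}
B.~Laurent and P.~Massart.
Adaptive estimation of a quadratic functional by model selection.
\emph{Ann. Statist.} 28, 2000.

\bibitem[LMSY22]{LMSY22}
S.~Liu, S.~Mohanty, T.~Schramm, and E.~Yang.
Testing thresholds for high-dimensional sparse random geometric graphs.
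\emph{STOC}, 2022.

\bibitem[MM26]{MM26}
C.~Mao and V.~Muthukumar.
Recovery of latent inner products from an anisotropic Gaussian random geometric graph.
arXiv:2607.23723, 2026.

\bibitem[MW26]{MW26}
C.~Mao and T.~L.~H. Wee.
Optimal detection of geometry in random graphs and kernel matrices at critical thresholds.
arXiv:2610.15272, 2026.

\bibitem[MWX26]{MWX26}
C.~Mao, Y.~Wu, and J.~Xu.
Random geometric graphs with smooth kernels: sharp detection threshold and a spectral conjecture.
arXiv:2602.14998, 2026.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[PW20]{PW20}
Y.~Polyanskiy and Y.~Wu.
Application of the information-percolation method to reconstruction problems on graphs.
\emph{Math. Stat. Learn.} 2, 2020.

\end{thebibliography}

\end{document}
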